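\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\el}{\operatorname{ell}}
\newcommand{\hp}{\operatorname{hp}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The aspherical locus of rational Cherednik and symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

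\section{Introduction}

For most values of the parameter, a rational Cherednik algebra is Morita equivalent to its spherical subalgebra. The remaining values are called aspherical, and they are the main obstruction in the theory of shift functors and localization. Bezrukavnikov and Etingof proved (\cite{BE}, Theorem 4.1) that a parameter is aspherical if and only if it is aspherical for a proper parabolic subgroup, or the algebra has a nonzero finite dimensional module without invariants. This determines the aspherical locus of the symmetric group, whose finite dimensional modules are classified. For other groups the second condition is hard to control, and they left the determination of the locus as an open problem.

The goal of this paper is to replace that condition by a computation with traces, and to find the aspherical locus in cases where it was unknown. We work with all symplectic reflection algebras.

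More precisely, let $G\subset Sp(V)$ be a finite group, and $\Sigma(G)$ its aspherical locus. Let $\el(G)$ be the number of conjugacy classes in $G$ without eigenvalue $1$, and $\hp(G)$ the dimension of the zeroth Poisson homology of $V/G$. We define a polynomial matrix $\Phi_G(c)$ of size $\el(G)\times\hp(G)$, and show that
$$
\Sigma(G)=\{c:\ \operatorname{rk}\Phi_{G'}(c')<\el(G')\text{ for some parabolic subgroup }G'\subset G\},
$$
where $c'$ is the restriction of $c$ to $G'$ (Theorem \ref{main}). This bounds the codimension of every component of $\Sigma(G)$. In particular, $\Sigma(G)$ is a finite union of hyperplanes if $\el(G')=\hp(G')$ for all $G'$.

Our main application is a proof of Etingof's conjecture (\cite{E}, Conjecture 5.3), which lists the aspherical parameters of the wreath product $S_n\ltimes\Gamma^n$ for any nontrivial finite subgroup $\Gamma\subset SL_2(\CC)$ (Theorem \ref{wreath}). Etingof showed that the listed hyperplanes are aspherical. To our knowledge, the converse was known only for $n=1$ (\cite{CBH}) and for cyclic $\Gamma$, where it was proved by Dunkl and Griffeth \cite{DG} using generalized Jack polynomials. Our argument is uniform in $\Gamma$. Its key input is the computation of Poisson homology by Etingof and Schedler \cite{ES1}.

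Next, we turn to complex reflection groups. Bellamy, Etingof and Thompson (\cite{BET}, Appendix) showed that in this case the aspherical locus is \emph{contained} in a finite union of hyperplanes. It is natural to expect that it always \emph{is} such a union. We show that this is false, and prove what is true instead: every component of the locus is a rational affine subspace (Theorem \ref{linear}). For the groups $G(r,p,n)$, $n\ge 3$, we describe the locus completely (Theorem \ref{grpn}). Its components have codimension at most $2$, and codimension $2$ occurs for infinitely many groups, for instance for $G(16,4,3)$ (Corollary \ref{codim}).

{\bf Remarks.} 1. Our treatment of $G(r,p,n)$ rests on the norm formulas of \cite{DG}. That paper also contains a corollary about the aspherical values of $G(r,p,n)$. We do not use it, and we have not compared its formulation with Theorem \ref{grpn}. Corollary \ref{codim} shows that no list of hyperplanes can be the answer in general.

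2. We do not give explicit lists for the exceptional groups, or for $G(r,p,2)$ with even $p$. To these only Theorems \ref{main} and \ref{linear} apply. The groups $H_3$ and $G_{12}$ are treated in \cite{BPu,BPo}.

\section{Symplectic reflection algebras}

\subsection{Definitions}

Let $(V,\omega)$ be a finite dimensional complex symplectic vector space, and $G\subset Sp(V)$ a finite group. Let $S$ be the set of $s\in G$ with $\operatorname{rk}(s-1)=2$. For $s\in S$, let $\omega_s$ be the form with kernel $V^s$ which agrees with $\omega$ on $\im(s-1)$. Let $\cc$ be the space of conjugation invariant functions $S\to\CC$.

\begin{definition}[\cite{EG}]
For $c\in\cc$, the symplectic reflection algebra $H_c=H_c(G,V)$ is the quotient of $TV\rtimes G$ by the relations
\begin{equation}\label{rel}
[u,v]=\omega(u,v)+\sum_{s\in S}c_s\,\omega_s(u,v)s,\qquad u,v\in V.
\end{equation}
Let $e=e_G=|G|^{-1}\sum_{g\in G}g$. The \emph{aspherical locus} $\Sigma(G)$ is the set of $c$ such that $H_ceH_c\ne H_c$. A nonzero $H_c$-module killed by $e$ is called aspherical.
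\end{definition}

We filter $H_c$ by $\deg V=1$, $\deg G=0$. Then $\operatorname{gr}H_c=SV\rtimes G$ (\cite{EG}, Theorem 1.3). The subspace $V^G$ contributes a Weyl algebra as a tensor factor and does not affect $\Sigma(G)$, so we assume that $V^G=0$. The algebra $H_0$ is simple, so $0\notin\Sigma(G)$. A parameter is aspherical for a product of groups if and only if it is aspherical for one of the factors.

If $G=W\subset GL(\h)$ and $V=\h\oplus\h^*$, then $H_c$ is the rational Cherednik algebra, up to rescaling $c$ by $-2$. In this case $c$ is aspherical if and only if category $\mathcal O$ contains an aspherical module (\cite{BE}, Theorem 4.1(i)). In the normalization of \cite{BE},
\begin{equation}\label{typeA}
\Sigma(S_n)=Q_n:=\{-i/j:\ 0<i<j\le n\}
\end{equation}
(\cite{BE}, Corollary 4.2, completing \cite{GS}).

\subsection{Parabolic subgroups}

A parabolic subgroup $G'\subset G$ is the stabilizer of a vector in $V$. We let it act on the invariant complement $V'$ of $V^{G'}$, and write $c'$ for the restriction of $c$ to $S\cap G'$. The next proposition is contained in \cite{BE} for Cherednik algebras. In general it follows from Losev's completion theorem, as we recall for completeness.

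\begin{proposition}\label{par}
(i) If $c'\in\Sigma(G')$ for a parabolic subgroup $G'$, then $c\in\Sigma(G)$.

(ii) If $c'\notin\Sigma(G')$ for all proper parabolic subgroups $G'$, then $H_c/H_ceH_c$ is finite dimensional.
\end{proposition}

\begin{proof}
Let $H_\hbar$ be the Rees algebra of $H_c$, with $\deg\hbar=2$, and let $B_\hbar=H_\hbar/H_\hbar eH_\hbar$. Then $c\notin\Sigma(G)$ if and only if $\hbar$ is nilpotent in $B_\hbar$. Since $B_\hbar$ is graded, this can be tested in its completion at $0$.

Let $b\in V$ and $G'=G_b$. By \cite{L1}, Theorem 1.2.1 and Section 2, completion at the orbit of $b$ is exact on finitely generated modules. Moreover, the completion of $H_\hbar$ is isomorphic over $\CC[[\hbar]]$ to a matrix algebra over the completion at $0$ of the Rees algebra of $H_{c'}(G',V)$, and modulo $\hbar$ this is the standard isomorphism of skew group algebras. Modulo $\hbar$, the idempotent $e$ is equivalent to $e_{G'}$ placed in one diagonal entry. Equivalence of idempotents lifts, so they generate the same ideal. Thus $c'\notin\Sigma(G')$ if and only if $\hbar$ is nilpotent in the completion of $B_\hbar$ at $b$. This implies (i).

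The Rees algebra of $H_c/H_ceH_c$ is a quotient of $B_\hbar$ without $\hbar$-torsion. Under the assumption of (ii), its completion at any $b\neq0$ has no $\hbar$-torsion and is killed by a power of $\hbar$, so it vanishes. Hence $\operatorname{gr}(H_c/H_ceH_c)$ is supported at $0$.
\end{proof}

\section{Traces and the aspherical locus}

\subsection{Traces of the whole algebra}

For an algebra $A$, let $HH_0(A)=A/[A,A]$. Let $R=\CC[\cc]$, and let $\bH$ be the $R$-algebra defined by (\ref{rel}), with $R$ in filtration degree $0$. An element $g\in G$ is \emph{elliptic} if $V^g=0$. Let $\el(G)$ be the number of elliptic conjugacy classes.

The following lemma is a version in families of a result of Konstein and Tyutin \cite{KT}.

\begin{lemma}\label{hh}
$HH_0(\bH)$ is a free $R$-module, with a basis given by representatives of the elliptic conjugacy classes.
\end{lemma}

\begin{proof}
Let $M$ be the $R$-span of the elliptic elements and $[\bH,\bH]$. We show that every element with symbol $fg$, where $f\in S^dV$ and $g\in G$, lies in $M$. We use induction on $d$, and for fixed $d$ on $\dim V^g$.

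For $v\in V$ and $f_1\in S^{d-1}V$, the commutator $[v,f_1g]$ has symbol $(v-gv)f_1g$. Since $V=V^g\oplus\im(g-1)$, we may assume that $f\in S^d(V^g)$. If $V^g=0$, we are done. Otherwise choose $0\neq u\in V^g$. The space $V^g$ is symplectic, so $f=\{u,f_2\}$ with $f_2\in S^{d+1}(V^g)$. By (\ref{rel}), modulo terms of lower degree,
$$
[u,f_2g]=[u,f_2]g=fg+\sum_{s\in S:\ su\ne u}c_sf_s\,sg,\qquad f_s\in S^dV.
$$
It remains to check that $\dim V^{sg}<\dim V^g$ for each $s$ in this sum.

The group $G$ lies in a maximal compact subgroup of $Sp(V)$, so it preserves a quaternionic structure on $V$. Then $\im(s-1)$ is a quaternionic line, so it either lies in $\im(g-1)$ or meets it in $0$. In the first case $V^g\subset V^s$, contrary to $su\neq u$. So we are in the second case. If $sgv=v$, then $(g-1)v=(s^{-1}-1)v$, and both sides must vanish. Hence $V^{sg}=V^g\cap V^s\subsetneq V^g$.

Thus $N=HH_0(\bH)$ is generated by $\el(G)$ elements. By \cite{AFLS}, $\dim HH_j(H_0)$ is the number of conjugacy classes with $\dim V^g=j$. So the fiber of $N$ at $c=0$ has dimension $\el(G)$, and $HH_1(H_0)=0$. The Hochschild complex of $\bH$ over $R$ consists of free $R$-modules, so $\operatorname{Tor}_1^R(N,\CC_0)$ is a quotient of $HH_1(H_0)$ and vanishes. Therefore $N$ is free of rank $\el(G)$ near $0$, and the generators satisfy no relation.
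\end{proof}

\subsection{Traces of the spherical subalgebra}

Let $\hp(G)$ be the dimension of $(SV)^G/\{(SV)^G,(SV)^G\}$. It is finite (see \cite{ES2}). Choose homogeneous invariants $f_1,\dots,f_{\hp(G)}$ which give a basis of this space, and lift them to elements $\tilde f_j\in e\bH e$.

We have $\operatorname{gr}(e\bH e)=R\otimes(SV)^G$, and the commutator induces on it the standard Poisson bracket (\cite{EG}, Section 2). By induction on degree, the $\tilde f_j$ span $HH_0(e\bH e)$ over $R$.

Let $\Phi_G$ be the matrix over $R$ whose columns express the classes of the $\tilde f_j$ in the basis of Lemma \ref{hh}. The proof of that lemma is an algorithm for computing it. Put
$$
D(G)=\{c\in\cc:\ \operatorname{rk}\Phi_G(c)<\el(G)\}.
$$
Since $xey\equiv eyxe$ modulo commutators, $H_ceH_c$ and $eH_ce$ have the same image in $HH_0(H_c)$. Hence
\begin{equation}\label{coker}
HH_0(H_c/H_ceH_c)=\operatorname{Coker}\Phi_G(c).
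\end{equation}
In particular $D(G)\subset\Sigma(G)$. So $0\notin D(G)$, and $\hp(G)\ge\el(G)$. If these two numbers are equal, then $D(G)$ is the zero set of the nonzero polynomial $\det\Phi_G$.

\subsection{The main theorem}

\begin{theorem}\label{main}
(i) $c\in\Sigma(G)$ if and only if $c'\in D(G')$ for some parabolic subgroup $G'$ (possibly $G$ itself). In particular, $\Sigma(G)$ is Zariski closed.

(ii) Every irreducible component of $\Sigma(G)$ has codimension at most $1+\max_{G'}(\hp(G')-\el(G'))$.

(iii) Every component of codimension $1$ is a hyperplane. Thus if $\hp(G')=\el(G')$ for all parabolic $G'$, then $\Sigma(G)$ is a finite union of hyperplanes.
\end{theorem}

\begin{proof}
(i) The ``if'' part follows from (\ref{coker}) and Proposition \ref{par}(i). Conversely, let $c\in\Sigma(G)$, and let $G'$ be a minimal parabolic subgroup with $c'\in\Sigma(G')$. By Proposition \ref{par}(ii), $H_{c'}(G',V')$ has a finite dimensional aspherical module. Its character is a nonzero trace on the quotient by the ideal generated by $e_{G'}$. So $c'\in D(G')$ by (\ref{coker}).

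(ii) Every component of the zero set of the maximal minors of an $i\times j$ polynomial matrix, $i\le j$, has codimension at most $j-i+1$.

(iii) Let $Z$ be such a component, and let $G'$ be a minimal parabolic subgroup with $c'\in\Sigma(G')$ for all $c\in Z$. For $c$ in a dense open subset of $Z$, the algebra $H_{c'}(G',V')$ has a nonzero finite dimensional module. The group $G'$ has countably many characters, so one character $\chi$ occurs for a Zariski dense set of $c\in Z$. Take the trace of $\sum_i[p_i,q_i]$, where $p_i,q_i$ is a symplectic basis of $V'$. We get
$$
\tfrac12\dim V'\cdot\chi(1)+\sum_{s\in S\cap G'}c_s\chi(s)=0
$$
on $Z$. This is an affine linear equation with nonzero constant term.
\end{proof}

\section{Wreath products}

\subsection{The aspherical locus}

We follow the notation of \cite{E}. Let $\Gamma\subset SL_2(\CC)$ be a nontrivial finite subgroup, and let $\Gamma_n=S_n\ltimes\Gamma^n$ act on $(\CC^2)^n$. For $u\in\CC^2$ and $\gamma\in\Gamma$, let $u_i$ and $\gamma_i$ be their copies in the $i$-th place. Put $s_{ij}^\gamma=s_{ij}\gamma_i\gamma_j^{-1}$. The parameters are a number $k$ and a class function $c$ on $\Gamma$ with $c_1=1$. The relations are
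\begin{align*}
[u_i,v_j]&=k\sum_{\gamma\in\Gamma}\omega(\gamma u,v)s_{ij}^\gamma\qquad(i\ne j),\\
[u_i,v_i]&=\omega(u,v)\Big(\sum_{\gamma\in\Gamma}c_\gamma\gamma_i-k\sum_{j\ne i}\sum_{\gamma\in\Gamma}s_{ij}^\gamma\Big).
\end{align*}

The McKay correspondence identifies the representation ring of $\Gamma$ with an affine root lattice, in which the regular representation is the minimal imaginary root $\delta$. For an element $\beta$ with character $y$, let $\beta_0$ be the multiplicity of the trivial representation, and put
$$
(\lambda,\beta)=|\Gamma|^{-1}\sum_\gamma c_\gamma y(\gamma).
$$
This encodes $c$ as a weight $\lambda$ with $(\lambda,\delta)=1$. We denote the algebra by $H_{\lambda,k}$. For $n=1$ it does not depend on $k$, and we denote it by $H_\lambda(\Gamma)$.

\begin{theorem}\label{wreath}
The parameter $(\lambda,k)$ is aspherical for $\Gamma_n$ if and only if $k\in Q_n$, or
$$
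(\lambda,\beta)=k(a-b)
$$
for a positive real root $\beta$ and positive integers $a,b$ with $ab\le n$ and $b>\beta_0$.
\end{theorem}

Write $\beta=\alpha+N\delta$ with $\alpha$ a finite root, and $m=b-a$. Then the second family consists of the hyperplanes
$$
(\lambda,\alpha)+km+N=0,\qquad |m|\le n-1,\qquad 0\le N\le\sqrt{n+\tfrac{m^2}4}+\tfrac m2-1.
$$
So Theorem \ref{wreath} is Conjecture 5.3 of \cite{E}. Combined with \cite{E}, Theorem 5.5, it gives the following.

\begin{corollary}
The algebra $eH_{\lambda,k}e$ has infinite homological dimension exactly on the hyperplanes of Theorem \ref{wreath}.
\end{corollary}

\subsection{Proof of Theorem \ref{wreath}}

Let $X_n$ be the union of the hyperplanes in the theorem. We use four known results.

(a) $X_n\subset\Sigma(\Gamma_n)$ (\cite{E}, Theorem 5.4, based on \cite{EM}).

(b) $\hp(\Gamma_n)=\el(\Gamma_n)$ (\cite{ES1}, Section 1.2).

(c) For a finite dimensional representation $L$ of $\Gamma_n$, the set of $(\lambda,k)$ such that $L$ extends to an $H_{\lambda,k}$-module is Zariski closed (Losev; \cite{E}, Proposition 2.4).

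(d) Taking the class of a module is a bijection from the finite dimensional simple $H_\lambda(\Gamma)$-modules to the simple roots of the finite root system of real roots orthogonal to $\lambda$, with the positivity inherited from the affine root system (\cite{CBH}).

We prove $\Sigma(\Gamma_n)\subset X_n$ by induction on $n$. Assume that this inclusion fails. Fix $u,v\in\CC^2$ with $\omega(u,v)=1$.

{\it Step 1. Reduction to a hyperplane.} A proper parabolic subgroup is conjugate to $\Gamma_{n_0}\times S_{n_1}\times\dots\times S_{n_j}$ with $n_0<n$. By induction and (\ref{typeA}), it has no aspherical parameters outside $X_n$. So $\Sigma(\Gamma_n)\setminus X_n\subset D(\Gamma_n)$ by Theorem \ref{main}(i).

By (b), $D(\Gamma_n)$ is a hypersurface. Hence it has an irreducible component $Z\not\subset X_n$ of codimension $1$. By Proposition \ref{par}(ii), there is a finite dimensional aspherical module at each point of $Z\setminus X_n$. By countability, one nonzero representation $L$ of $\Gamma_n$ with $eL=0$ extends to a module on a Zariski dense subset of $Z$. By (c), it extends at every point of $Z$.

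Let $\chi$ be the character of $L$. The trace of $[u_1,v_1]$ vanishes, so on $Z$ we have
\begin{equation}\label{first}
\sum_\gamma c_\gamma\chi(\gamma_1)=k\sum_{j\ne1}\sum_\gamma\chi(s_{1j}^\gamma).
\end{equation}
The constant term of this equation is $\chi(1)\neq0$. Therefore $Z$ is the hyperplane (\ref{first}).

{\it Step 2. $Z$ is not of the form $k=\mathrm{const}$.} Assume that it is, so that the numbers $c_\gamma$ for nontrivial conjugacy classes are free coordinates on $Z$. An elliptic element of $\Gamma_n$ is conjugate to $\gamma_1\sigma g$, where $\gamma\ne1$, $\sigma$ is the cycle $(1,\dots,\ell)$, and $g$ involves only the last $n-\ell$ places.

The vectors $\bar u=u_1+\dots+u_\ell$ and $\bar v=v_1+\dots+v_\ell$ commute with $\sigma g$, so $\chi([\bar u,\bar v]\sigma g)=0$. The elements $\gamma_i\sigma g$, $i\le\ell$, are conjugate to each other. Hence this identity says that $\ell\sum_\gamma c_\gamma\chi(\gamma_1\sigma g)$ is constant on $Z$. Since $\chi(\gamma_1\sigma g)$ depends only on the conjugacy class of $\gamma$, it vanishes for $\gamma\neq1$.

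Thus $\chi$ vanishes on all elliptic elements. By Lemma \ref{hh}, the trace of the module $L$ is identically zero, which is absurd.

{\it Step 3. The structure of $L$.} By Step 2, $Z$ meets $\{k=0\}$ in a hyperplane of the space of weights $\lambda$. Let $\lambda$ be a very general point of it. We have $H_{\lambda,0}=S_n\ltimes H_\lambda(\Gamma)^{\otimes n}$, and this algebra acts on $L$.

All real roots orthogonal to $\lambda$ are proportional. So by (d), $H_\lambda(\Gamma)$ has exactly one finite dimensional simple module $Y$, and its class is a positive real root $\beta$. Consequently, each finite dimensional simple $H_{\lambda,0}$-module is the tensor product of $Y^{\otimes n}$ and an irreducible representation of $S_n$. Therefore
$$
L\cong\pi\otimes Y^{\otimes n}
$$
as a $\Gamma_n$-module, for some nonzero representation $\pi$ of $S_n$, possibly reducible.

Let $\psi$ and $y$ be the characters of $\pi$ and $Y$. Then $\chi(g)$ is the value of $\psi$ on the underlying permutation of $g$, times the product of the values of $y$ on the cycle products of $g$.

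{\it Step 4. The constituents of $\pi$ are rectangles.} Let $J=\sum_{j<n}s_{jn}$ be the Jucys--Murphy element, and put $x=\psi(J)/\psi(1)\in\QQ$. Equation (\ref{first}) becomes
$$
(\lambda,\beta)=kx.
$$
We claim that $J$ acts on $\pi$ by the scalar $x$. This is clear for $n=1$, so let $n\ge2$. The relations give
\begin{multline*}
[u_1+u_2,v_1+v_2]=\sum_\gamma c_\gamma(\gamma_1+\gamma_2)-k\sum_\gamma(2-\tr\gamma)s_{12}^\gamma\\
-k\sum_{j\ge3}\sum_\gamma(s_{1j}^\gamma+s_{2j}^\gamma).
\end{multline*}
Multiply this by $s_{12}$ and apply $\chi$. The left side gives $0$. Let $z$ be a $3$-cycle and $d=\dim Y$. For $j\geq 3$ and $i=1,2$ we have
\begin{gather*}
\chi(\gamma_is_{12})=\psi(s_{12})y(\gamma)d^{n-2},\qquad
\chi(s_{12}^\gamma s_{12})=\psi(1)|y(\gamma)|^2d^{n-2},\\
\chi(s_{ij}^\gamma s_{12})=\psi(z)d^{n-2}.
\end{gather*}
Also $\sum_\gamma(2-\tr\gamma)|y(\gamma)|^2=|\Gamma|(\beta,\beta)=2|\Gamma|$. Dividing by $2|\Gamma|d^{n-2}$, we find that on $Z$
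$$
(\lambda,\beta)\psi(s_{12})=k\big(\psi(1)+(n-2)\psi(z)\big).
$$
Take a point of $Z$ with $k\ne0$ and multiply by $(n-1)/k$. Since $J^2=n-1+\sum_{i\ne j}s_{in}s_{jn}$, we obtain $x\psi(J)=\psi(J^2)$. Hence
$$
\psi\big((J-x)^2\big)=0.
$$
As $J$ is diagonalizable with real eigenvalues, the claim follows.

The eigenvalues of $J$ on an irreducible representation are the contents of the removable boxes of its Young diagram, and these are distinct. So every constituent of $\pi$ is the rectangle with $b$ rows of length $a$, where $ab=n$ and $a-b=x$. (The same condition appears in \cite{EM} as an obstruction to deforming a simple module.)

Finally, $eL=(\pi\otimes(Y^\Gamma)^{\otimes n})^{S_n}$ and $\dim Y^\Gamma=\beta_0$. By Schur--Weyl duality, $eL=0$ forces $b>\beta_0$. So $Z\subset X_n$, a contradiction. The theorem is proved.

\section{Complex reflection groups}

\subsection{Linearity of the aspherical locus}

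Let $W\subset GL(\h)$ be a complex reflection group. For an irreducible representation $\tau$ of $W$, let $M_c(\tau)$ be the standard module in the category $\mathcal O_c$, and $L_c(\tau)$ its simple quotient. Let $h_\tau(c)$ be the eigenvalue of the Euler element on $\tau\subset M_c(\tau)$. The differences $h_\sigma-h_\tau$ are linear functions of $c$.

\begin{theorem}\label{linear}
Every irreducible component of $\Sigma(W)$ is an affine subspace, defined by equations of the form $h_\sigma(c)-h_\tau(c)=q$ with $q\in\QQ$.
\end{theorem}

\begin{proof}
We use the following theorem of Losev (\cite{L2}, Proposition 4.2), which extends a result of Rouquier \cite{R}. There is a lattice $\Lambda$ in $\cc$ of rank $\dim\cc$, spanning $\cc$, on which all $h_\sigma-h_\tau$ take integer values, with this property. If $\tilde c-c\in\Lambda$, and the relations $h_\sigma-h_\tau\in\QQ_{>0}$ define the same order at $c$ and at $\tilde c$, then there is an equivalence $\mathcal O_c\to\mathcal O_{\tilde c}$ taking $M_c(\sigma)$ to $M_{\tilde c}(\sigma)$ for all $\sigma$. (For $\Lambda$ one takes a suitable sublattice of finite index in the lattice of integral shifts with trivial KZ twist.)

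Let $c\in\Sigma(W)$, and let $L_c(\tau_0)$ be aspherical. Let $F$ be the affine subspace defined by all the equations $h_\sigma-h_\tau=q\in\QQ$ which hold at $c$. Its direction is rational with respect to $\Lambda$, so $F\cap(c+\Lambda)$ is Zariski dense in $F$.

Let $\tilde c\in F\cap(c+\Lambda)$. The differences $h_\sigma-h_\tau$ which are rational at $c$ have the same value at $\tilde c$, and the others remain irrational. So Losev's theorem applies. Write $[L_c(\tau_0)]=\sum n_\sigma[M_c(\sigma)]$. The same formula holds at $\tilde c$, and $n_\sigma\ne0$ only if $h_\sigma(c)-h_{\tau_0}(c)\in\ZZ$. Up to a power of $t$, the Hilbert series of $eL_c(\tau_0)$ is
$$
\sum_\sigma n_\sigma t^{h_\sigma(c)-h_{\tau_0}(c)}\sum_{j\ge0}\dim(S^j\h^*\otimes\sigma)^Wt^j,
$$
and this does not change when $c$ is replaced by $\tilde c$. Thus $\tilde c\in\Sigma(W)$.

Since $\Sigma(W)$ is closed, $F\subset\Sigma(W)$. There are only countably many subspaces $F$, so each irreducible component of $\Sigma(W)$ is one of them.
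\end{proof}

\subsection{The groups $G(r,p,n)$}

Let $W=G(r,p,n)$ and $m=r/p$. We use the parameters of \cite{DG} for $G(r,1,n)$. They are a number $c_0$, attached to the transpositions and normalized as in (\ref{typeA}), and numbers $d_l$, $l\in\ZZ/r$, with sum zero. Let $\cc_m$ be the subspace where $d_{l+m}=d_l$ for all $l$. For $n\ge3$ this is the parameter space of $W$. Put $T=m\ZZ/r\ZZ$; it has $p$ elements. For $l\in\ZZ/r$, let $[l]$ be its representative in $\{0,\dots,r-1\}$.

A \emph{rectangle} is a tuple $\rho=(l,k,a,b)$, where $l\in\ZZ/r$ and $k,a,b$ are positive integers with $k<br$ and $r\nmid k$. Its \emph{area} is $ab$, its \emph{ends} are $l,\,l-k\in\ZZ/r$, and its hyperplane is
$$
P_\rho:\qquad k=d_l-d_{l-k}+r(a-b)c_0.
$$
We say that $\rho$ \emph{covers} $t\in\ZZ/r$ if $k\le[l-t]+(b-1)r$. If $k<(b-1)r$, then $\rho$ covers all residues. Otherwise it covers exactly the arc $l+1,l+2,\dots,l-k$ of the circle $\ZZ/r$.

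A family of rectangles is \emph{admissible} if its total area is at most $n$, all its ends are pairwise distinct, and each element of $T$ is covered by one of its members.

\begin{theorem}\label{grpn}
Let $n\ge3$. A parameter $c\in\cc_m$ is aspherical for $G(r,p,n)$ if and only if $c_0\in Q_n$, or $c$ lies on the hyperplanes of all members of an admissible family.
\end{theorem}

\begin{example}
For type $D_n$ we have $r=p=2$ and $d_l=0$, and an admissible family has one member. So $\Sigma(D_n)$ consists of $Q_n$ and the numbers $\frac k{2(a-b)}$, where $a\ne b$, $ab\le n$, $k$ is odd and $1\le k\le2b-3$. In particular, $c_0=\frac1{2n-2}$, $d_l=0$ is spherical for $D_n$, although it is aspherical for $B_n$.
\end{example}

\subsection{Two lemmas on $G(r,1,n)$}

The simple modules $L_c(\mu)$ in category $\mathcal O$ for $G(r,1,n)$ are labeled by $r$-partitions $\mu=(\mu^l)_{l\in\ZZ/r}$ of $n$. For a box $x$ in row $i$ and column $j$ of $\mu^l$, we write $x=(i,j)$, $l(x)=l$ and $\ct(x)=j-i$.

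Let $\zeta=e^{2\pi\sqrt{-1}/r}$, and let $\zeta_i$ be the diagonal reflection with $\zeta$ in the $i$-th place. Let $e_t$ be the idempotent of the linear character which is trivial on $S_n$ and takes $\zeta_i$ to $\zeta^t$. Rescaling all $\zeta_i$ by a power of $\zeta$ shifts the indices of $e_t$, $d_l$ and $\mu^l$ simultaneously. So it suffices to prove the next two lemmas for $t=0$.

\begin{lemma}\label{nec}
Suppose that $e_tL_c(\mu)=0$. Then there exist $l\in\ZZ/r$ and integers $k,a,b,u,v$, with $b\ge1$ and $u,v\ge0$, such that
$$
1\le k\le[l-t]+(b-1)r,\qquad k=d_l-d_{l-k}+r(a-b)c_0,
$$
the diagram $\mu^l$ contains the box $(b+u,a+v)$, and row $u+1$ of $\mu^{l-k}$ has length $v$.
\end{lemma}

\begin{proof}
The invariant vector of lowest degree in $M_c(\mu)$ lies in the radical of the contravariant form, so its norm vanishes. By \cite{DG}, Theorem 3.1, this norm is $n!$ times a product of linear factors of two kinds. In both, $0\le l,l'<r$, $k\equiv l-l'\pmod r$, and $(i,j)$ is a box of $\mu^l$.

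A factor of the first kind involves the last box $(i',j')$ of a row of $\mu^{l'}$. It is
$$
k-d_l+d_{l'}-r(j-i-j'+i'-1)c_0,\qquad 1\le k\le l-l'+(i-i')r.
$$
Here we take $u=i'-1$ and $v=j'$.

A factor of the second kind involves the number $\ell$ of rows of $\mu^{l'}$. It is
$$
k-d_l+d_{l'}-r(j-i+\ell)c_0,\qquad 1\le k\le l-l'+(i-\ell-1)r.
$$
Here we take $u=\ell$ and $v=0$.

In both cases put $b=i-u$ and $a=j-v$. The bound on $k$ implies that $b\ge1$.
\end{proof}

The modules in the next lemma go back to \cite{EM} and \cite{M}. For one rectangle, the statement is Lemma 3.3 of \cite{DG}.

\begin{lemma}\label{suf}
Let $\rho_i=(l_i,k_i,a_i,b_i)$ be rectangles with pairwise distinct ends and total area $n$. Let $\mu^{l_i}$ consist of $b_i$ rows of length $a_i$, and let the other $\mu^l$ be empty. If $c\in F:=\bigcap_iP_{\rho_i}$ and $\rho_1$ covers $t$, then $e_tL_c(\mu)=0$.
\end{lemma}

\begin{proof}
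The conclusion says that the contravariant form vanishes on $e_0M_c(\mu)$. This is a closed condition, so we may take $c$ to be a very general real point of $F$. Here $F$ is taken in the whole parameter space of $G(r,1,n)$. As the ends are distinct, the functions $c_0$ and $d_{l_i}-d_{l_1}$, $i>1$, are algebraically independent on $F$.

We recall \cite{DG}, Theorem 1.3 and Lemma 2.1 with its proof. For generic parameters, $M_c(\mu)$ has an orthogonal basis of joint eigenvectors of the $\zeta_i$ and the Dunkl--Opdam operators $z_i$, unitriangular with respect to a monomial basis. To a basis vector $f$ are attached an ordering $x_1,\dots,x_n$ of the boxes and a function $S$ from the boxes to $\ZZ_{\ge0}$, with the following properties.

(1) The eigenvalues of $\zeta_i$ and $z_i$ on $f$ are $\zeta^{l(x_i)-S(x_i)}$ and
$$
S(x_i)+1-d_{l(x_i)}+d_{l(x_i)-S(x_i)-1}-r\ct(x_i)c_0.
$$
The sequence of triples $(S(x_i),l(x_i),\ct(x_i))$ determines $f$.

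(2) The norm of $f$ is
$$
\prod_x\prod_{j=1}^{S(x)}\big(j-d_{l(x)}+d_{l(x)-j}-r\ct(x)c_0\big),
$$
times a fraction whose denominator is a product of terms $j-d_{l(x)}+d_{l(x')}-r(\ct(x)-\ct(x'))c_0$ with $j\ge1$.

(3) $e_0f=0$ unless $S$ increases strictly down the columns and $S(x)\equiv l(x)\pmod r$ for all $x$.

By the algebraic independence, the eigenvalues in (1) still determine the triples at our point $c$. So the basis specializes to an orthogonal basis there. For the same reason, the denominator in (2) does not vanish at $c$.

Suppose that $e_0f\ne0$. By (3), the corner $x=(b_1,a_1)$ of $\mu^{l_1}$ satisfies $S(x)\ge[l_1]+(b_1-1)r\ge k_1$. The factor of (2) with this $x$ and $j=k_1$ vanishes on $P_{\rho_1}$. So $f$ lies in the radical, and hence so does $e_0f$.
\end{proof}

\subsection{Proof of Theorem \ref{grpn}}

For $c\in\cc_m$ and any $n$, the Cherednik algebra of $G(r,1,n)$ is $\bigoplus_{j=0}^{p-1}\zeta_1^jH_c(W)$, and $\zeta_1$ normalizes $H_c(W)$ and $W$. Induction and restriction between these algebras preserve category $\mathcal O$ and the absence of $W$-invariants. Also $e_W=\sum_{t\in T}e_t$. Hence $c\in\Sigma(W)$ if and only if some $L_c(\mu)$ is killed by all $e_t$, $t\in T$.

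The ``if'' part now follows from Proposition \ref{par}(i). Indeed, we apply (\ref{typeA}) to the parabolic subgroup $S_n$, and Lemma \ref{suf} to the parabolic subgroup $G(r,p,n')$, where $n'$ is the total area of the family.

For the converse we need one more lemma. From now on, all hyperplanes are taken inside $\cc_m$.

\begin{lemma}\label{dup}
Let $m\ge2$, and let $\rho=(l,k,a,b)$ be a rectangle with $P_\rho\neq\emptyset$ which covers at least $p/q$ elements of $T$. Suppose that $qab\le n$, and that either $q=2$, or $q=3$ and $a=b$. Then there is an admissible family all of whose members have hyperplane $P_\rho$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ does not cover all of $T$. The elements of $T$ which it covers are consecutive. Adding a multiple of $m$ to $l$ rotates them and preserves $P_\rho$. So at most $q$ distinct rotations of $\rho$ cover $T$. If $m\nmid k$, their ends are pairwise distinct.

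If $m\mid k$, then $P_\rho$ is given by $k=r(a-b)c_0$. So $a\neq b$ and $q=2$, and $P_\rho$ does not depend on $l$. Moreover, the elements of $T$ which are covered do not change when $l$ varies in $\{jm,\dots,jm+m-1\}$. So we can move the second rectangle to make its ends differ modulo $m$ from those of the first.
\end{proof}

Let $L_c(\mu)$ be killed by all $e_t$, $t\in T$. We may assume that $c_0\notin Q_n$, and that $c$ is not on the hyperplane of any admissible family with one member. If $\rho=(l,k,a,b)$ is a rectangle with $c\in P_\rho$, then $(l,k,a+1,b+1)$ has the same hyperplane and covers all residues. So its area exceeds $n$, and we get
\begin{equation}\label{bound}
n\le ab+a+b\le2ab+1.
\end{equation}

For each $t\in T$, take $l,k,a,b,u,v$ as in Lemma \ref{nec}. We claim that $(l,k,a,b)$ is a rectangle, i.e., that $r\nmid k$ and $a\ge1$.

If $r\mid k$, then $\mu^l$ contains the box $(b+u,a+v)$, and its row $u+1$ has length $v$. So $a\le0$, and $\mu^l$ contains a hook with $b-a$ boxes. Then $c_0=-(k/r)/(b-a)$ with $0<k/r<b-a\le n$, contrary to $c_0\notin Q_n$.

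If $r\nmid k$ and $a\le0$, then $n\ge|\mu^l|+|\mu^{l-k}|\ge b+v\ge b+1-a$. Then the rectangle $(l,k,1,b+1-a)$ is admissible by itself, and its hyperplane contains $c$. This is also excluded, and the claim is proved.

Among the rectangles obtained in this way, choose a minimal subfamily $\rho_1,\dots,\rho_q$ covering $T$. Use the index $i$ for the data of $\rho_i$, and put $n_i=a_ib_i\le|\mu^{l_i}|$. No single $\rho_i$ covers $T$, so $q\ge2$ and each $\rho_i$ covers an arc. Arcs with a common initial point or a common final point are nested. So by minimality the $l_i$ are pairwise distinct, and so are the $l_i-k_i$. In particular, $\sum n_i\le n$. If no $l_i-k_i$ equals any $l_j$, the family is admissible, and we are done.

So assume that $l_1-k_1=l_2$. The diagram $\mu^{l_2}$ contains the box $(b_2,a_2)$, and its row $u_1+1$ has length $v_1$. Hence $u_1\ge b_2$ or $v_1\ge a_2$. Therefore
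$$
|\mu^{l_1}|\ge(b_1+u_1)(a_1+v_1)\ge n_1+w,\qquad w:=\min(a_1b_2,a_2b_1).
$$
Thus $n\ge\sum n_i+w$. On the other hand, (\ref{bound}) gives $n\le2n_1+1$ and $n\le2n_2+1$. It follows that $q=2$, $w=1$ and $n_1=n_2$. So one of the two rectangles is a row, and the other is a column of the same length. In particular, $a_1-b_1=b_2-a_2$.

If $m=1$, then all $d_l$ vanish, and adding the equations of $P_{\rho_1}$ and $P_{\rho_2}$ gives $k_1+k_2=0$, which is impossible. If $m\ge2$, then one of $\rho_1,\rho_2$ covers at least half of $T$, and Lemma \ref{dup} provides an admissible family through $c$. The theorem is proved.

\subsection{Components of codimension two}

\begin{corollary}\label{codim}
Let $W=G(r,p,n)$, $n\ge3$.

(i) Every irreducible component of $\Sigma(W)$ has codimension at most $2$.

(ii) If $n$ is even, or $p\le2$, or $p=r$, then $\Sigma(W)$ is a finite union of hyperplanes.

(iii) If $n$ is odd, $p\ge4$ and $r/p\ge4$, then $\Sigma(W)$ has an irreducible component of codimension $2$.
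\end{corollary}

\begin{proof}
(i), (ii). Suppose that $c\in\Sigma(W)$ lies on no hyperplane contained in $\Sigma(W)$. Then $m\ge2$, since $\cc_1$ is a line. Take a minimal admissible family through $c$, with areas $n_1\ge\dots\ge n_q$. We have $q\ge2$, and (\ref{bound}) gives $\sum n_i\le n\le2n_q+1$. So either $q=3$ and all $n_i=1$, or $q=2$ and $n_1\le n_2+1$.

If the areas are all equal, then Lemma \ref{dup}, applied to a member covering the most elements of $T$, gives an aspherical hyperplane through $c$. Hence $q=2$, $n_1=n_2+1$, and $n=2n_2+1$ is odd. If $p\le2$, then Lemma \ref{dup} applies to $\rho_2$, so $p\ge3$. Finally, $c\in P_{\rho_1}\cap P_{\rho_2}\subset\Sigma(W)$. This proves (i) and (ii).

(iii) Write $n=2a+1$, and put
$$
\rho_1=(0,1,a+1,1),\qquad\rho_2=(-2,r-3,a,1).
$$
The first rectangle covers all residues except $0$, and the second covers $-1,0,1$. The ends $0,-1,-2,1$ are distinct even modulo $m$. So the family is admissible, and $\Sigma(W)$ contains the subspace $F$ of codimension $2$ given by
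$$
1=d_0-d_{-1}+rac_0,\qquad r-3=d_{-2}-d_1+r(a-1)c_0.
$$

Suppose that $F$ is not a component. Then it lies in an aspherical hyperplane. The function $c_0$ is not constant on $F$. So by Theorem \ref{grpn}, there is an admissible family all of whose members have the same hyperplane $P\supset F$.

The equation of a member is a linear combination of the two equations of $F$. It involves at most two of the variables $d_l$, with coefficients $1$ and $-1$, and its constant term $k$ is positive. So it is one of these two equations.

If it is the first, then each member has $k=1$ and $l\in T$, and its width exceeds its height by $a$. Since $2(a+1)>n$, the family consists of one row of length $a+1$. This row does not cover $l\in T$.

If it is the second, then each member has $k=r-3$ and $l\equiv-2\pmod m$, and its width exceeds its height by $a-1$. Since $2(a+1)>n$, each member is a row of length $a$, and it covers exactly one element of $T$. There are at most $n/a\le3<p$ members.

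In both cases $T$ is not covered, a contradiction.
\end{proof}

\begin{example}
For $G(16,4,3)$ the parameter space has dimension $4$, and the plane
$$
d_0-d_3+16c_0=1,\qquad d_2-d_1=13
$$
is an irreducible component of the aspherical locus. Thus in Theorem \ref{linear} one cannot replace affine subspaces by hyperplanes, and in Theorem \ref{main}(iii) the assumption $\hp(G')=\el(G')$ cannot be dropped.
\end{example}

\end{document}
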